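\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newtheorem*{claim*}{Claim}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathbb{S}^1}
\newcommand{\aff}{\mathrm{Aff}}
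\newcommand{\homeo}{\mathrm{Homeo}}
\newcommand{\psl}{\mathrm{PSL}}
\newcommand{\tpsl}{\widetilde{\mathrm{PSL}}}
\newcommand{\SO}{\mathrm{SO}}
\renewcommand{\setminus}{\smallsetminus}

\title[Non-discrete actions on the circle]{Non-discrete actions on the circle with no bound on the number of fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A point is rigid for a group of homeomorphisms if it is fixed by all elements close enough to the identity. We prove that a subgroup of $\mathrm{Homeo}_+(\mathbb{S}^1)$ has no rigid point if and only if its closure is conjugate to $\mathrm{SO}(2)$, or to a finite cover of $\mathrm{PSL}(2,\mathbb{R})$ or of $\mathrm{Homeo}_+(\mathbb{S}^1)$. In particular, these are the only closed transitive subgroups. This answers a question of Ghys, which Giblin and Markovic had settled for groups containing a non-constant path. We deduce a trichotomy for all non-elementary groups, which contains the theorem of Bonatti, Carnevale, and Triestino on non-locally discrete groups with at most $N$ fixed points. We also obtain the corresponding classification on the real line.
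\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be the circle $\T=\RR/\ZZ$ or the line $\RR$, and let $\homeo_+(M)$ be the group of its orientation-preserving homeomorphisms, with the compact-open topology. A subgroup $G$ carries the induced topology, and we write $\overline G$ for its closure. This paper is about the following problem.

\begin{question}
What can the closure of a non-discrete subgroup of $\homeo_+(M)$ be?
\end{question}

On the circle there are three classical answers:
\begin{itemize}
\item the group of rotations $\SO(2)$;
\item for $k\ge1$, the group $\psl^{(k)}(2,\RR)$ of all lifts of M\"obius transformations to the $k$-fold cover of the circle;
\item for $k\ge 1$, the group $\homeo_+^{(k)}(\T)$ of all lifts of elements of $\homeo_+(\T)$ to the same cover.
\end{itemize}
We call a subgroup of $\homeo_+(\T)$ \emph{classical} if it is conjugate to one of these. Ghys \cite[\S4]{Ghys} asked whether every closed subgroup acting transitively is classical. Giblin and Markovic \cite[Theorem 1.2]{GM} proved this under an additional assumption.

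\begin{theorem}[Giblin--Markovic]\label{t.GM}
A closed transitive subgroup of $\homeo_+(\T)$ containing a non-constant continuous path is classical.
\end{theorem}

To apply this to the closure of a given group, one has to establish transitivity and find a path. Bonatti, Carnevale, and Triestino \cite[Theorem C]{BCT} did so for groups \emph{with at most $N$ fixed points}, that is, groups in which only the identity fixes more than $N$ points. We follow their terminology. A subgroup $G\le\homeo_+(\T)$ is \emph{non-elementary} if it preserves no Borel probability measure. It then has a unique minimal set $\Lambda$, which is the circle or a Cantor set \cite[Proposition 5.6]{Ghys}, and an open interval is \emph{non-wandering} if it meets $\Lambda$. The group is \emph{non-locally discrete} if, for some non-wandering interval $I$, the identity of $I$ is a uniform limit of non-trivial restrictions $g|_I$ with $g\in G$.

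\begin{theorem}[Bonatti--Carnevale--Triestino]\label{t.BCT}
Every non-elementary, non-locally discrete subgroup of $\homeo_+(\T)$ with at most $N$ fixed points has closure conjugate to some $\psl^{(k)}(2,\RR)$.
\end{theorem}

The assumption of non-local discreteness cannot be dropped, by examples of Kova\v{c}evi\'c \cite{Ko}; see Carnevale \cite{Car} and Kim and Triestino \cite{KT} for recent work on such examples. Here we remove the bound on the number of fixed points from Theorem \ref{t.BCT}, and both transitivity and the path from Theorem \ref{t.GM}. There is only one obstruction to having a classical closure.

\begin{definition}
A point $p\in M$ is \emph{rigid} for $G\le\homeo_+(M)$ if its stabilizer is open in $G$, that is, if all elements of $G$ in some neighborhood of the identity fix $p$.
\end{definition}

\begin{theoremA}\label{tA.circle}
Let $G\le\homeo_+(\T)$ be any subgroup. Then $\overline G$ is classical if and only if $G$ has no rigid point.
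\end{theoremA}

For a closed group, the rigid points are those with countable (possibly finite) orbit. Thus Ghys's question has a positive answer. Recall that a topological group is \emph{non-archimedean} if its open subgroups form a basis of neighborhoods of the identity.

\begin{corA}\label{cA.ghys}
Let $G\le\homeo_+(\T)$ be a closed subgroup.
\begin{enumerate}
\item If $G$ has no countable orbit, and in particular if $G$ is transitive, then $G$ is classical.
\item If $G$ acts minimally, then $G$ is either classical or non-archimedean.
\end{enumerate}
\end{corA}

\begin{remark}
It follows that any subgroup which is transitive on positively ordered quadruples is dense in $\homeo_+(\T)$. In \cite{GM} this is obtained for groups that are \emph{continuously} transitive on quadruples.
\end{remark}

In terms of fixed points, we get the following statement.

\begin{theoremA}\label{tA.trichotomy}
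Let $G\le\homeo_+(\T)$ be non-elementary. Then exactly one of the following holds:
\begin{enumerate}
\item $G$ is conjugate to a dense subgroup of $\psl^{(k)}(2,\RR)$, for some $k\ge1$;
\item $G$ is conjugate to a dense subgroup of $\homeo_+^{(k)}(\T)$, for some $k\ge1$;
\item whenever a sequence $(g_j)$ in $G$ converges to the identity uniformly on a non-wandering interval $I$, the number of fixed points of $g_j$ in $I$ tends to infinity.
\end{enumerate}
\end{theoremA}

\begin{remark}
Theorem \ref{t.BCT} follows at once. Indeed, a single sequence converging to the identity on $I$, with boundedly many fixed points in $I$, excludes (3). In case (2), every neighborhood of the identity contains non-trivial elements with arbitrarily many fixed points, because sign changes of $g(x)-x$ survive approximation.

All three cases occur among non-discrete minimal groups. The group of real-analytic diffeomorphisms is in case (2), although each of its non-trivial elements has finitely many fixed points. For case (3), see Example \ref{e.lamination}.
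\end{remark}

We derive these results from a classification on the line. Let $T(x)=x+1$, let $\homeo_\ZZ(\RR)$ be the centralizer of $T$ in $\homeo_+(\RR)$, and let $\tpsl(2,\RR)\le\homeo_\ZZ(\RR)$ be the group of all lifts of M\"obius transformations.

\begin{theoremA}\label{tA.line}
A subgroup $G\le\homeo_+(\RR)$ has no rigid point if and only if $\overline G$ is conjugate to one of the following groups:
\begin{enumerate}
\item $\{x\mapsto ax+b: a\in\Delta,\ b\in\RR\}$, where $\Delta$ is a closed subgroup of $\RR_{>0}$;
\item $\tpsl(2,\RR)$;
\item $\homeo_\ZZ(\RR)$;
\item $\homeo_+(\RR)$.
\end{enumerate}
\end{theoremA}

\begin{remark}
For an arbitrary $G\le\homeo_+(M)$, let $R$ be the closure of the set of rigid points. The case $R=\varnothing$ is settled above. If $R=M$, then $\overline G$ is non-archimedean; this class contains all discrete groups, and we do not attempt to classify it. In the remaining case, each component $I$ of $M\setminus R$ has open stabilizer. The restriction of this stabilizer to $I$ has no rigid point, so Theorem \ref{tA.line} describes its closure in $\homeo_+(I)$.
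\end{remark}

The paper is organized as follows. Section \ref{s.prelim} collects the known results that we need; Theorems \ref{t.GM} and \ref{t.BCT} are not among them. As in \cite{GM}, the proof considers the action on $n$-tuples for increasing $n$. Since no paths are available, we study closed sets of tuples that are locally preserved by the elements near the identity, in the spirit of the local orbits of Hjorth \cite{Hjorth}. The heart of the paper is Section \ref{s.invariant}. There we show that, in the first dimension where a non-trivial such set exists, one finds graphs of continuous equivariant functions (Proposition \ref{p.continuity}), which are moreover globally defined (Proposition \ref{p.operations}). In Section \ref{s.classification} we compose these functions to identify an open subgroup with a space of tuples, so that the group is a Lie group, and we prove the main results.

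\section{Preliminaries}\label{s.prelim}

\subsection{Rigid points}
The group $\homeo_+(M)$ is Polish. By monotonicity, a sequence in $\homeo_+(\RR)$ converges to a given homeomorphism as soon as it does so pointwise on a dense set. The set of rigid points of a subgroup $G$ is $G$-invariant.

\begin{lemma}\label{l.rigid}
Let $G\le\homeo_+(M)$. The groups $G$ and $\overline G$ have the same rigid points, namely the points whose $\overline G$-orbit is countable. If these points are dense, then $\overline G$ is non-archimedean.
\end{lemma}

\begin{proof}
If $U\subset\homeo_+(M)$ is open and $G\cap U$ fixes $p$, then so does $\overline G\cap U$. An open subgroup of $\overline G$ has countable index by separability, and a closed subgroup of countable index is open by Baire's theorem. This proves the first assertion. If rigid points are dense, then by monotonicity every neighborhood of the identity contains the pointwise stabilizer of a finite set of rigid points, which is an open subgroup.
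\end{proof}

\begin{example}\label{e.lamination}
Take a simple closed geodesic on a closed orientable hyperbolic surface. Let $\mathcal L$ be the set of pairs of endpoints of its lifts to the disc, and let $G\le\homeo_+(\T)$ be the group of all elements preserving $\mathcal L$. It contains the surface group, so it is minimal and non-elementary. As $\mathcal L$ is closed and discrete in the space of pairs of distinct points, $G$ is closed and the endpoints of the lifts are rigid.

Given a lift, apply a generator of its stabilizer in the surface group on the shorter of the two arcs that it bounds, and the identity on the other arc. This defines non-trivial elements of $G$ with arbitrarily short support. So $G$ is not discrete.
\end{example}

\subsection{Some classical results}
The first result is H\"older's theorem \cite[Theorem 6.10]{Ghys}; see also \cite{Navas}.

\begin{theorem}[H\"older]\label{t.holder}
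Let $Z\le\homeo_+(\RR)$ act freely. Then $Z$ is trivial, or conjugate to $\langle T\rangle$, or there is a continuous non-decreasing surjection $\RR\to\RR$ which semi-conjugates $Z$ to a dense group of translations.
\end{theorem}

A locally Euclidean group is a Lie group \cite{Gleason,MZ}, and the faithful transitive actions of connected Lie groups on the line are known since Lie (see \cite[\S4.1]{Ghys} or \cite[\S1.4]{Navas}). Together, these facts give the following.

\begin{theorem}[Lie, Gleason, Montgomery--Zippin]\label{t.lie}
Let $H\le\homeo_+(\RR)$ be transitive and homeomorphic to $\RR^n$, with $n\ge2$. Then $H$ is conjugate to the affine group $\aff_+(\RR)$ or to $\tpsl(2,\RR)$.
\end{theorem}

The next result, which goes back to Antonov \cite{Antonov} (see \cite[\S5.2]{Ghys}), is used only for Theorem \ref{tA.trichotomy}.

\begin{theorem}[Antonov]\label{t.antonov}
Let $G\le\homeo_+(\T)$ be non-elementary and minimal. Then $G$ commutes with some $\gamma\in\homeo_+(\T)$ of finite order such that, on the circle $\T/\langle\gamma\rangle$, any proper closed interval can be sent into any non-empty open interval by an element of $G$.
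\end{theorem}

We also record a standard fact about normalizers.

\begin{lemma}\label{l.normalizer}
An element of $\homeo_+(\RR)$ which normalizes a dense group of translations is affine. The groups $\aff_+(\RR)$ and $\tpsl(2,\RR)$ are their own normalizers in $\homeo_+(\RR)$.
\end{lemma}

\begin{proof}
If $g$ normalizes the translations by a dense subgroup $A\le\RR$, then $g(a)=g(0)+\theta(a)$ for $a\in A$, where $\theta$ is an increasing automorphism of $A$. Such a map is linear, so $g$ is affine. This applies when $g$ normalizes $\aff_+(\RR)$, whose commutator subgroup is the group of translations.

If $g$ normalizes $\tpsl(2,\RR)$, it commutes with the positive generator $T$ of the center, so it induces a circle homeomorphism normalizing $\psl(2,\RR)$. After composition with a M\"obius transformation, this homeomorphism fixes $\infty\in\RR\mathrm P^1$. It then normalizes the stabilizer $\aff_+(\RR)$ of $\infty$, and so belongs to it.
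\end{proof}

\section{Locally invariant sets}\label{s.invariant}

In this section $G$ is a subgroup of $\homeo_+(\RR)$, acting diagonally on each $\RR^n$. The words ``for small $g$'' mean ``for all $g$ in some symmetric neighborhood of the identity in $G$''. A \emph{box} is a product of non-empty bounded open intervals, and $\RR^0$ is a point. We reorder coordinates freely when writing a box as a product. For $K\subset B\times W$ and $b\in B$, the \emph{fiber} over $b$ is $K_b=\{w\in W:(b,w)\in K\}$. Closed subsets, closures and boundaries of locally invariant sets are taken relative to the ambient open set.

\subsection{Basic results}

\begin{definition}
Let $V\subset\RR^n$ be open.
\begin{itemize}
\item A subset $A\subset V$ is \emph{locally invariant} in $V$ if, for every compact $Q\subset V$, we have $g(A\cap Q)\subset A$ for small $g$.
\item A function $f:V\to\RR$ is \emph{locally equivariant} if, for every compact $Q\subset V$, we have $f\circ g=g\circ f$ on $Q$ for small $g$. An \emph{operation} is a continuous locally equivariant function.
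\item The group $G$ is \emph{flexible} on $V$ if, for every box $B\subset V$, the only closed locally invariant subsets of $B$ are $\varnothing$ and $B$.
\end{itemize}
\end{definition}

Local invariance is preserved by finite intersections and by restriction to a smaller open set. It is also preserved by taking complements and closures, as one sees by applying the definition to a compact neighborhood of $Q$. Hence it is preserved by taking boundaries. Being an operation is a local property. If $f$ is an operation on $V$ and $h\in G$, then $hfh^{-1}$ is an operation on $h(V)$.

\begin{lemma}\label{l.one}
If $G$ has no rigid point, then it is flexible on $\RR$.
\end{lemma}

\begin{proof}
Let $K$ be a non-empty proper closed locally invariant subset of an open interval $I$. Some component of $I\setminus K$ has an endpoint $p\in K$, say its left endpoint. For small $g$, the points $g^{\pm1}(p)$ lie in $K$ and are close to $p$, so both are at most $p$. Hence $g(p)=p$, and $p$ is rigid.
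\end{proof}

\begin{lemma}\label{l.identity}
Let $G$ be flexible on a connected open set $V$. Then every non-empty locally invariant subset of $V$ is dense. If $\varphi,\psi$ are operations on $V$, then one of the relations $\varphi<\psi$, $\varphi=\psi$, $\varphi>\psi$ holds throughout $V$.
\end{lemma}

\begin{proof}
A closed locally invariant subset contains every box of $V$ that it meets. So it is open, and equal to $\varnothing$ or $V$. Apply this to the closure of the given set, and to the set $\{\varphi=\psi\}$.
\end{proof}

The next lemma says that an isolated compact piece of a fiber cannot disappear when the base point moves.

\begin{lemma}\label{l.persistence}
Let $V\subset\RR^p$ and $W\subset\RR^q$ be open, with $G$ flexible on $V$, and let $K$ be closed and locally invariant in $V\times W$. Let $W'$ be an open set with compact closure in $W$. If a fiber $K_b$ meets $W'$ but not $\partial W'$, then $K_{b'}$ meets $W'$ for every $b'$ near $b$.
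\end{lemma}

\begin{proof}
By compactness, there is a box $B\subset V$ around $b$ such that $K$ misses $B\times\partial W'$. Put
\[
K'=K\cap(B\times W')=K\cap(B\times\overline{W'}).
\]
The part of $K'$ over a compact subset of $B$ is a compact subset of $B\times W'$, so small elements send it into $K'$. Thus the projection of $K'$ to $B$ is closed and locally invariant. It contains $b$, so it equals $B$.
\end{proof}

\begin{remark}\label{r.minmax}
Let $B\times J$ be a box, with $J$ an interval, and let $K$ be closed and locally invariant in it. Suppose that all the fibers $K_b$ are non-empty and lie in one compact subset of $J$. Then $b\mapsto\min K_b$ is lower semicontinuous and $b\mapsto\max K_b$ is upper semicontinuous. Both functions are locally equivariant. Indeed, for $Q\subset B$ compact and $g$ small, local invariance applied to $g$ and $g^{-1}$ gives $g(K_b)=K_{g(b)}$ for all $b\in Q$.
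\end{remark}

Because $G$ sends boxes to boxes, operations can be continued indefinitely.

\begin{lemma}\label{l.extension}
Let $X\subset\RR^n$ be a convex, open, $G$-invariant set on which $G$ is flexible. Every operation on a box $B\subset X$ extends to an operation on $X$. Every operation on $X$ is equivariant under an open subgroup of $G$.
\end{lemma}

\begin{proof}
Let $f$ be an operation on $B=I\times C$, where $I$ is an interval. We first extend it to any box $B^*=I^*\times C\subset X$ with $I\subset I^*$. Fix $a\in I$. Call a box $B'=I'\times C'\subset B^*$ \emph{good} if $a\in I'$ and $B'$ carries an operation which agrees with $f$ at some point of $B'\cap B$. By Lemma \ref{l.identity}, it then agrees with $f$ on all of $B'\cap B$. If two good boxes intersect, their intersection is a box containing a point $(a,c)\in B$, so their operations agree on it. Hence $f$ extends to an operation, still denoted by $f$, on the union $\Omega$ of the good boxes.

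We check that $\Omega$ is locally invariant in $B^*$. Let $Q\subset B^*$ be compact, with projection $Q'\subset C$. For small $g$ we have $g(Q)\subset B^*$, $g^{-1}(a)\in I$, and
\begin{equation}\label{eq.good}
f(a,g(c))=g\bigl(f(g^{-1}(a),c)\bigr)\quad\text{for all }c\in Q'.
\end{equation}
Let $x=(u,c)\in Q$ lie in a good box $B'=I'\times C'$. Replacing $I'$ by $I'\cup I$, we may assume $I\subset I'$. The box $g(B')\cap B^*$ contains $g(x)$ and $(a,g(c))$. It carries the operation $gfg^{-1}$, which agrees with $f$ at $(a,g(c))$ by \eqref{eq.good}. So it is good, and $g(x)\in\Omega$.

Thus $B^*\setminus\Omega$ is a proper closed locally invariant subset of $B^*$, and must be empty. Enlarging one factor at a time, we extend $f$ to any box of $X$ containing $B$. Consequently, a germ of operation at a point of a box of $X$ extends to that box, uniquely by Lemma \ref{l.identity}. The germs of operations therefore form a covering space of $X$. As $X$ is simply connected, $f$ extends to $X$.

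Finally, let $f$ be an operation on $X$. For small $g$, the operations $f$ and $g^{-1}fg$ agree at a given point, hence everywhere. So the subgroup $\{g\in G:fg=gf\}$ is open.
\end{proof}

\subsection{Invariant graphs}\label{ss.graphs}

Fix $\ell\in\{1,\infty\}$. When $\ell=1$, we assume that $G\le\homeo_\ZZ(\RR)$. For $n\ge1$, set
\[
X_n=\{x\in\RR^n: 0<|x_i-x_j|<\ell\text{ for all }i\ne j\},\qquad X_n^+=\{x\in X_n:x_1<\dots<x_n\}.
\]
In particular $X_1=\RR$. The set $X_n^+$ is convex, open and $G$-invariant, and the other components of $X_n$ are obtained from it by permuting coordinates.

\begin{proposition}\label{p.continuity}
Assume that $G$ is flexible on $X_n$. Let $B\times J\subset X_{n+1}$ be a box, with $J$ an interval, and let $K$ be closed and locally invariant in $B\times J$. Suppose that the fibers $K_b$ lie in one compact subset of $J$, and that $K_b$ is a single point for a dense set of $b\in B$. Then $K$ is the graph of an operation on $B$.
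\end{proposition}

\begin{proof}
The projection of $K$ to $B$ is closed and dense, so no fiber is empty. By Remark \ref{r.minmax}, the functions $f^-(b)=\min K_b$ and $f^+(b)=\max K_b$ are locally equivariant, and respectively lower and upper semicontinuous. It suffices to prove that $f^-=f^+$.

\begin{claim}\label{c.convex}
Write $B=C\times I$, where $I$ is any one of the $n$ factors. For $c\in C$ and $u_0<u<u_1$ in $I$, we have
\[
f^-(c,u)\ge\min\{f^-(c,u_0),f^-(c,u_1)\},\qquad f^+(c,u)\le\max\{f^+(c,u_0),f^+(c,u_1)\}.
\]
\end{claim}

\begin{proof}[Proof of claim]
Suppose that the first inequality fails. Then $f^-(c,\cdot)$ attains its minimum $r$ on $[u_0,u_1]$ at an interior point, and not at the endpoints. Regard $K$ as fibered over the box $C\times J\subset X_n$, with fibers in $I$. The fiber over $(c,r)$ meets the interval $(u_0,u_1)$ but not its boundary. By Lemma \ref{l.persistence}, the fiber over $(c,r')$ meets this interval for some $r'<r$, contrary to the definition of $r$. The second inequality is symmetric.
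\end{proof}

Assume for a contradiction that $s=f^-(b_0)$ is smaller than $t=f^+(b_0)$ for some $b_0\in B$. The set
\[
A=\{b\in B: f^-(b)\le s\text{ and }f^+(b)\ge t\}
\]
is then non-empty, and closed in $B$. The next two claims show that it is at least as large as a hypersurface.

\begin{claim}\label{c.plane}
Suppose $n\ge2$, and write $B=C\times W$, where $W$ is the product of any two factors. Let $(c,w_0)\in A$, and let $P\subset W$ be a compact rectangle with $w_0$ in its interior. Then one of the two coordinate projections of $A_c\cap P$ has non-empty interior.
\end{claim}

\begin{proof}[Proof of claim]
Otherwise, we can find an open rectangle $W'\subset P$ around $w_0$ such that $A_c\cap\partial W'=\varnothing$, by choosing the endpoints of its two factors outside the two projections. The set $A_c\cap W'$ is compact and non-empty, so we can define
\[
t^*=\max\{f^+(c,w):w\in A_c\cap W'\}\ge t.
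\]
Consider the open set $V=\{(c',s',t')\in C\times J\times J:s'<t'\}$. It lies in $\RR^n$, since two coordinates of $B\times J$ have been deleted and one has been doubled. In fact $V\subset X_n$, because the open interval $J$ has length at most $\ell$. So $G$ is flexible on $V$. The set
\[
E=\{(c',s',t',w)\in V\times W: f^-(c',w)\le s'\text{ and }f^+(c',w)\ge t'\}
\]
is closed and locally invariant in $V\times W$. For $t'\ge t$, its fiber over $(c,s,t')$ is contained in $A_c$. Hence the fiber over $(c,s,t^*)$, which meets $W'$, does not meet $\partial W'$. By Lemma \ref{l.persistence}, the fiber over $(c,s,t')$ meets $W'$ for some $t'>t^*$. This gives $w\in A_c\cap W'$ with $f^+(c,w)>t^*$, a contradiction.
\end{proof}

\begin{claim}\label{c.projection}
There are a decomposition $B=C\times I$, with $I$ one of the factors, and a box $C'\subset C$, such that $A$ meets $\{c\}\times I$ for every $c\in C'$.
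\end{claim}

\begin{proof}[Proof of claim]
For $S\subset\{1,\dots,n\}$, let $\pi_S$ be the projection to the coordinates in $S$. Choose $S$ maximal such that $\pi_S(A)$ has non-empty interior; the empty set of indices has this property. It is enough to show that $|S|\ge n-1$.

Suppose that $i\ne j$ are both outside $S$. Exhaust $B$ by boxes with compact closures $Q_r\subset B$, $r\ge1$. Let $y\in\pi_S(A)$, and apply Claim \ref{c.plane}, in the directions $i$ and $j$, at a point of $A$ over $y$. We obtain $k\in\{i,j\}$, an integer $r$, and a non-empty open interval $L$ with rational endpoints, such that
\[
\{y\}\times L\subset\pi_{S\cup\{k\}}(A\cap Q_r).
\]
For each of the countably many triples $(k,r,L)$, the set of $y$ satisfying this inclusion is closed, because $A\cap Q_r$ is compact. By Baire's theorem, one of these sets has non-empty interior. Then so does $\pi_{S\cup\{k\}}(A)$, contrary to maximality.
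\end{proof}

Put $B'=C'\times I$. The set $D=\{b\in B':f^-(b)=f^+(b)\}$ is dense by assumption, and it is a $G_\delta$ since $f^+-f^-$ is upper semicontinuous. Write $f$ for the common value of $f^\pm$ on $D$. By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kechris}, the fiber $D_c$ is dense in $I$ for a dense set of $c\in C'$.

Fix such a $c$, and choose $u$ with $(c,u)\in A$; note that $u\notin D_c$. For any $u_0,u_1\in D_c$ with $u_0<u<u_1$, Claim \ref{c.convex} gives
\begin{equation}\label{eq.sides}
\min\{f(c,u_0),f(c,u_1)\}\le s,\qquad\max\{f(c,u_0),f(c,u_1)\}\ge t.
\end{equation}
So $f$ takes no value in $(s,t)$ on $\{c\}\times D_c$. As $c$ varies, these sets have dense union in $B'$. Therefore the open set $\{b\in B':s<f^-(b)\text{ and }f^+(b)<t\}$ is empty, and $f$ takes no value in $(s,t)$ on the whole of $D$.

It follows that $D^-=\{b\in D:f(b)\le s\}$ is locally invariant in $B'$, since $f^\pm$ are locally equivariant and $g(s)<t$ for small $g$. This set is non-empty by \eqref{eq.sides}, hence dense in $B'$ by Lemma \ref{l.identity}. Lower semicontinuity now gives $f^-\le s$ on $B'$, which contradicts the second inequality in \eqref{eq.sides}.
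\end{proof}

\begin{proposition}\label{p.operations}
Assume that $G$ is flexible on $X_n$ but not on $X_{n+1}$. Then there are operations $f_0,\dots,f_n$ on $X_n^+$ such that
\begin{equation}\label{eq.insert}
(x_1,\dots,x_i,f_i(x),x_{i+1},\dots,x_n)\in X_{n+1}^+\quad\text{for all }x\in X_n^+\text{ and }0\le i\le n.
\end{equation}
\end{proposition}

\begin{proof}
Number the coordinates of $\RR^{n+1}$ from $0$ to $n$. Let $K$ be closed and locally invariant in a box $V\subset X_{n+1}^+$. We say that $K$ is \emph{crossed in direction $i$} if some compact segment in $V$, parallel to the $i$-th axis, meets $K$ and has both endpoints outside $K$.

\begin{claim*}
If $K$ is crossed in direction $i$, then there are a box $B\times J\subset V$, with $J$ the $i$-th factor, and an operation $f:B\to J$.
\end{claim*}

\begin{proof}[Proof of claim]
Let $\{b_0\}\times\overline J$ be the segment. For a small enough box $B$ around $b_0$, the fibers of $K$ over $B$ avoid a fixed neighborhood of $\partial J$, and they all meet $J$ by Lemma \ref{l.persistence}. By Remark \ref{r.minmax}, the function $f(b)=\min(K_b\cap J)$ is lower semicontinuous and locally equivariant on $B$. The closure of its graph in $B\times J$ is locally invariant, and its fiber over any continuity point of $f$ is a single point. Continuity points of a semicontinuous function are dense, so $f$ is an operation by Proposition \ref{p.continuity}.
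\end{proof}

By assumption, and after permuting coordinates, some box $V\subset X_{n+1}^+$ has a non-empty proper closed locally invariant subset. Its boundary $K$ is closed, locally invariant, non-empty and nowhere dense. Take a product of compact intervals in $V$ with a point of $K$ in its interior. Since $K$ is nowhere dense, we can perturb the intervals so that no vertex of the product lies in $K$. Among the faces meeting $K$, including the product itself, take one of least dimension. Its dimension is positive and its proper faces miss $K$. Hence $K$ is crossed in some direction $i$, and the claim gives an operation $f:B\to J$.

The graph $\Sigma$ of $f$ is closed and locally invariant in $B\times J$. We check that it is crossed in every direction $j\ne i$. Write $B=C\times I$, with $I$ the $j$-th factor. If $f(c,u)$ did not depend on $u$, it would define an operation $C\to J$. The graph of the latter would be a non-empty proper closed locally invariant subset of the box $C\times J\subset X_n$, which is impossible. So $f(c,u_0)\ne f(c,u_1)$ for some $c$ and some $u_0<u_1$. For $t$ strictly between these two values, the segment $\{c\}\times[u_0,u_1]\times\{t\}$ meets $\Sigma$, and its endpoints do not.

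Applying the claim to $\Sigma$, we now have, for every $i$, an operation $f_i$ satisfying \eqref{eq.insert} on some box of $X_n^+$. It extends to $X_n^+$ by Lemma \ref{l.extension}. Condition \eqref{eq.insert} consists of strict inequalities between $f_i$ and the operations $x\mapsto x_j$ and, when $\ell=1$, $x\mapsto x_j\pm1$. By Lemma \ref{l.identity}, these hold throughout $X_n^+$.
\end{proof}

\section{Groups without rigid points}\label{s.classification}

\subsection{Actions on the line}
The operations in one variable determine the appropriate value of $\ell$.

\begin{lemma}\label{l.two}
Let $G\le\homeo_+(\RR)$ have no rigid point. After a conjugation, one of the following holds:
\begin{itemize}
\item $G\le\aff_+(\RR)$;
\item $G\le\homeo_\ZZ(\RR)$, and $G$ is flexible on $X_2$ for $\ell=1$;
\item $G$ is flexible on $X_2$ for $\ell=\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{l.one}, $G$ is flexible on $\RR$, and in particular it acts minimally. Let $Z$ be the set of operations on $\RR$. By Lemma \ref{l.extension}, these are exactly the continuous maps commuting with an open subgroup of $G$.

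Let $f\in Z$. If $f$ had a local maximum at $u$, then $g^{\pm1}(f(u))=f(g^{\pm1}(u))\le f(u)$ for small $g$, and $f(u)$ would be rigid. Local minima are excluded in the same way, so $f$ is strictly monotone. A finite endpoint of $f(\RR)$ would also be rigid, so $f$ is a homeomorphism. If $f$ has a fixed point, it is the identity by Lemma \ref{l.identity}; in particular $f$ cannot be decreasing. Thus $Z$ is a subgroup of $\homeo_+(\RR)$ which acts freely and is normalized by $G$. We apply Theorem \ref{t.holder}.

Suppose that a map $h$ as in that theorem semi-conjugates $Z$ to a dense group of translations. The points where $h$ is not locally constant form the smallest non-empty closed $Z$-invariant set. This set is $G$-invariant, so it equals $\RR$, and $h$ is a homeomorphism. By Lemma \ref{l.normalizer}, $hGh^{-1}\le\aff_+(\RR)$.

Otherwise, either $Z$ is trivial and we take $\ell=\infty$, or we may assume $Z=\langle T\rangle$ and we take $\ell=1$. In the latter case $G$ commutes with the positive generator $T$. If $G$ were not flexible on $X_2$, Proposition \ref{p.operations} would give $f_1\in Z$ with $x<f_1(x)<x+\ell$ for all $x$. There is no such element.
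\end{proof}

\begin{lemma}\label{l.lie}
In the setting of \S\ref{ss.graphs}, let $G$ be closed, and flexible on $X_n$ but not on $X_{n+1}$, where $n\ge2$. Then $G$ is conjugate to $\aff_+(\RR)$ or to $\tpsl(2,\RR)$.
\end{lemma}

\begin{proof}
Take $f_0,\dots,f_n$ as in Proposition \ref{p.operations}. By Lemma \ref{l.extension}, they are all equivariant under an open subgroup $H\le G$. Let $\mathcal O$ be the set of continuous $H$-equivariant functions $X_n^+\to\RR$. Its elements are operations, and they include the coordinate functions. If $\ell=1$, then $\mathcal O$ is stable under adding integers.

\begin{claim*}
For every $x\in X_n^+$, the set $\mathcal O(x)=\{\varphi(x):\varphi\in\mathcal O\}$ is dense in $\RR$.
\end{claim*}

\begin{proof}[Proof of claim]
Let $\Phi=(\varphi_1,\dots,\varphi_n)\in\mathcal O^n$ satisfy $\Phi(x)\in X_n^+$. By Lemma \ref{l.identity}, $\Phi$ sends all of $X_n^+$ into $X_n^+$, so $f_i\circ\Phi\in\mathcal O$ for every $i$. By continuity, the closure $F$ of $\mathcal O(x)$ therefore satisfies
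\[
f_i(F^n\cap X_n^+)\subset F\quad\text{for }0\le i\le n.
\]
The set $F$ has at least $n$ points. When $\ell=1$, it has at least $n$ points in each interval $[a,a+1)$. Suppose that $(a,b)$ is a bounded component of $\RR\setminus F$. As $n\ge2$, there is $y\in F^n\cap X_n^+$ with $y_i=a$ and $y_{i+1}=b$ for some $i$. Then $f_i(y)\in F\cap(a,b)$, which is absurd. Unbounded components could occur only for $\ell=\infty$, and they are excluded in the same way by $f_0$ and $f_n$.
\end{proof}

Fix $x\in X_n^+$. For $y\in X_n^+$, Lemma \ref{l.identity} shows that $\varphi(x)\mapsto\varphi(y)$ is a well-defined increasing bijection $\mathcal O(x)\to\mathcal O(y)$. Both sets are dense, so it extends to a unique $h_y\in\homeo_+(\RR)$, and $h_y(x)=y$. The map $y\mapsto h_y$ is continuous, because its evaluation at each point of the dense set $\mathcal O(x)$ is continuous.

For $h\in H$, equivariance gives $h=h_{h(x)}$. The orbit $H(x)$ is locally invariant, hence dense in $X_n^+$. Moreover $H$ is closed in $\homeo_+(\RR)$, being an open subgroup of a closed group. Hence $h_y\in H$ for all $y$, and $y\mapsto h_y$ is a homeomorphism $X_n^+\to H$, with inverse $h\mapsto h(x)$.

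Thus $H$ is homeomorphic to $\RR^n$ and transitive on $\RR$. By Theorem \ref{t.lie}, it is conjugate to $\aff_+(\RR)$ or $\tpsl(2,\RR)$. Being open and connected, $H$ is the identity component of $G$, so it is normal. Lemma \ref{l.normalizer} gives $G=H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA.line}]
The listed groups are transitive, so one implication follows from Lemma \ref{l.rigid}. For the other, the same lemma allows us to assume that $G$ is closed. We apply Lemma \ref{l.two}.

If $G\le\aff_+(\RR)$, then $G$ is a Lie group. Its identity component is open, and so fixes no point. A connected subgroup of $\aff_+(\RR)$ without global fixed point contains all translations, so we are in case (1).

Otherwise $G$ is flexible on $X_2$, for a suitable $\ell$. If flexibility fails on some $X_n$, then Lemma \ref{l.lie} puts us in case (1) or (2). It remains to consider the case where $G$ is flexible on every $X_n$. Then every orbit in $X_n^+$ is dense, by Lemma \ref{l.identity}. If $\ell=\infty$, this means that any element of $\homeo_+(\RR)$ can be approximated by elements of $G$ on any finite set. As $G$ is closed, $G=\homeo_+(\RR)$. If $\ell=1$, the same argument with finite subsets of $[0,1)$ gives $G=\homeo_\ZZ(\RR)$.
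\end{proof}

\subsection{Actions on the circle}

\begin{proof}[Proof of Theorem \ref{tA.circle} and Corollary \ref{cA.ghys}]
Classical groups are transitive, so by Lemma \ref{l.rigid} a group with classical closure has no rigid point. Conversely, let $G$ have no rigid point, and let $\widetilde G\le\homeo_\ZZ(\RR)$ be the group of all lifts of elements of $\overline G$. This group is closed. It has no rigid point, because elements close to the identity have lifts close to the identity. So there is $\phi\in\homeo_+(\RR)$ such that $L=\phi\widetilde G\phi^{-1}$ is one of the groups of Theorem \ref{tA.line}.

The element $T'=\phi T\phi^{-1}$ is central in $L$ and moves every point to the right. Only three of the listed groups have non-trivial center: the group of translations, $\tpsl(2,\RR)$, and $\homeo_\ZZ(\RR)$. The last two have center $\langle T\rangle$, so for them $T'=T^k$ with $k\ge1$. Now $\phi$ induces a homeomorphism $\T\to\RR/\langle T'\rangle$ conjugating $\overline G$ to $L/\langle T'\rangle$. In the three cases, this group is respectively $\SO(2)$, $\psl^{(k)}(2,\RR)$, and $\homeo_+^{(k)}(\T)$.

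The corollary follows from the theorem and Lemma \ref{l.rigid}, since for a minimal action the set of rigid points is either empty or dense.
\end{proof}

To pass from an interval to the whole circle, we use the conjugation argument of \cite[\S4]{BCT}.

\begin{proof}[Proof of Theorem \ref{tA.trichotomy}]
Cases (1) and (2) are incompatible, as the number of fixed points is bounded in the first and not in the second. In both cases, approximating small rotations gives a sequence of fixed-point-free elements converging to the identity, so (3) fails.

Assume now that (3) fails. After passing to a subsequence, we have elements $g_j\in G$ converging to the identity uniformly on a non-wandering interval $I$, each with at most $N$ fixed points in $I$, for some $N$. As $\Lambda$ is perfect, $I$ contains $N+1$ disjoint non-wandering intervals. Passing to a further subsequence, we find a non-wandering interval $J\subset I$ in which no $g_j$ has a fixed point.

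If $\Lambda$ were a Cantor set, $J$ would contain the closure of a component of $\T\setminus\Lambda$. For large $j$, this component would meet its image under $g_j$, and hence coincide with it. Then $g_j$ would fix its endpoints, a contradiction. So $G$ is minimal.

Let $\gamma$ be given by Theorem \ref{t.antonov}, and put $W=\bigcup_i\gamma^i(J)$. The $g_j$ commute with $\gamma$, so they converge to the identity uniformly on $W$ and have no fixed point there. Let $p\in\T$ and $\varepsilon>0$. In the quotient $\T/\langle\gamma\rangle$, we can send the complement of the image of $J$ into an arbitrarily short interval avoiding the image of $p$. Thus there is $h\in G$ such that $p\in h(W)$ and all components of $\T\setminus h(W)$ are shorter than $\varepsilon$. The elements $hg_jh^{-1}$ move $p$, and converge to the identity uniformly on $h(W)$. By monotonicity, for large $j$ they move every point of the circle by less than $2\varepsilon$.

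Hence no point is rigid, and $\overline G$ is classical by Theorem \ref{tA.circle}. Since $G$ is non-elementary, $\overline G$ is not conjugate to $\SO(2)$. Therefore (1) or (2) holds.
\end{proof}

\end{document}
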